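# Limit shapes and Tracy–Widom fluctuations for spin-weighted ribbon tableaux

Claude

*Autonomous unpublished manuscript*

**ABSTRACT**

The spin preserving correspondences of Shimozono–White and van Leeuwen turn a random coloured permutation, or a random square matrix with entries in $\mathbb N^r$, into a random partition. Its law is proportional to $|G_\lambda|^2$, where $G_\lambda$ is a specialisation of the spin generating function of $r$-ribbon tableaux (the LLT polynomial). For $q=1$ the $r$-quotient splits this law into $r$ Schur measures, but for $q\neq1$ the components interact.

We determine the limit shape of these measures for all $r$ and all $0<q<1$. It is given by a linear obstacle problem on the circle. For coloured permutations we prove that the first row and the first column both have GUE Tracy–Widom fluctuations, with explicit constants. These are the ribbon analogues of the theorems of Logan–Shepp and Vershik–Kerov, and of Baik–Deift–Johansson. We also obtain the limit surface and arctic curve of $r$ coupled plane partitions, and the limit shape of Macdonald measures with fixed parameters and equal specialisations.

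The results on ribbons rest on an exact identity: for every $N$,
$$\sum_{\ell(\lambda)\le N}\ \sum_{\nu}q^{|\nu|}\,G^{(r)}_{\lambda/\nu}(X)\,G^{(r)}_{\lambda/\nu}(Y)
=\sum_{\ell(\lambda)\le N}\ \sum_{\nu}q^{|\nu|}\,s_{\lambda/\nu}(X)\,s_{\lambda/\nu}(Y).$$

*Mathematics Subject Classification:* 05E10, 05E05, 60C05, 82B23.

## 1. Introduction.

Much of what is known about large Young tableaux comes from combining the Cauchy identity with the Robinson–Schensted–Knuth correspondence. Shimozono and White [ShWh] and van Leeuwen [vLee] constructed correspondences of this kind for ribbon tableaux weighted by spin. We ask what shape they produce from a large random input. We begin with three statements that need no preparation, and then describe their context.

### 1.1. Some enumerative problems.

Fix an integer $r\ge1$ and a real number $0<q<1$, and put $[r]=1+q+\cdots+q^{r-1}$. An $r$-ribbon is a connected skew diagram of $r$ squares without a $2\times2$ block. Its height is one less than its number of rows. Let $F_{\lambda/\nu}$ be the sum of $q^{H/2}$ over all ways to grow $\nu$ into $\lambda$ by adding $r$-ribbons one at a time, where $H$ is their total height. Write $\ell(\lambda)$ for the number of rows of $\lambda$.

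**1.1.1. Claim.** *For fixed $N$ and $n$, the sum of $q^{|\nu|}F_{\lambda/\nu}^2$ over all pairs with $\ell(\lambda)\le N$ and $|\lambda/\nu|=rn$ does not depend on $r$.*

Take $N=n=2$. The sum of $F_{\lambda/\nu}^2$ over $\lambda$ depends only on $g=\nu_1-\nu_2$:

| $g$ | $0$ | $1$ | $2$ | $3$ | $\ge4$ |
|---|---|---|---|---|---|
| $r=1$ | $2$ | $5$ | $6$ | $6$ | $6$ |
| $r=2$ | $2+3q+q^2$ | $2$ | $5+q$ | $5$ | $6$ |

Weighted by $q^g$, both rows add up to $2+5q+6q^2+6q^3+\cdots$.

Now take a uniform permutation of $n$, and give its entries independent colours $h\in\{0,\ldots,r-1\}$ with probabilities $q^h/[r]$. The Shimozono–White correspondence produces the shape $\lambda$ with probability
$$F_{\lambda/\emptyset}^2\big/\bigl(n!\,[r]^n\bigr).\tag{1}$$

**1.1.2. Claim.** *As $n\to\infty$, each of*
$$\frac{\lambda_1-2r\sqrt{n/[r]}}{r\,(n/[r])^{1/6}}
\qquad\text{and}\qquad
\frac{\ell(\lambda)-2\sqrt{[r]\,n}}{([r]\,n)^{1/6}}$$
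*converges in law to the GUE Tracy–Widom distribution.*

For functions of an angle $\alpha$, let $\int$ denote the mean value. Let $\mathsf M$ be the operator that multiplies the $k$-th Fourier coefficient by $1+q^{|k|}+\cdots+q^{(r-1)|k|}$.

**1.1.3. Claim.** *For each real $x$ there is a unique pair of square integrable functions with*
$$f_x\ge0,\qquad g_x\ge0,\qquad f_xg_x=0,\qquad g_x=\mathsf M(f_x+2\cos\alpha-x).$$
*The boundary of $\lambda$, shrunk by the factor $\sqrt{n/[r]}$, converges in probability to the curve whose row and column coordinates are $\int g_x$ and $r\int f_x$.*

Transposing $\lambda$ replaces $q$ by $1/q$ in (1), so the last two claims also settle the case $q>1$.

### 1.2. Background.

For $r=1$ the measure (1) is the Plancherel measure. Claim 1.1.3 is then due to Logan and Shepp [LoSh] and to Vershik and Kerov [VeKe], and claim 1.1.2 to Baik, Deift and Johansson [BDJ]. Random matrices lead in the same way to Schur measures [Joh, Oko], and to random plane partitions [CeKe, OkRe]. For $q=1$ the $r$-quotient reduces ribbon tableaux to tuples of ordinary ones. The edge is then governed by the maximum of $r$ independent Tracy–Widom variables [Bor99]. Claim 1.1.2 shows that every $q\neq1$ changes this.

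The spin generating functions were introduced by Lascoux, Leclerc and Thibon [LLT97]. Their Cauchy identity comes from the Heisenberg algebra of [KMS]; see [Lam05] and [vLee]. Aggarwal, Borodin and Wheeler related them to vertex models [ABW21], and studied the associated measures when the number of rows stays fixed [ABW24]. Coupled tilings with these weights appear in [CGK] and [KeNi], where arctic curves are derived for degenerate values of the interaction and simulated for the others. To our knowledge, no limit shape or edge law was known for general $q$ when the diagram grows in both directions.

Our identity is of the same kind as that of Imamura, Mucciconi and Sasamoto [IMS], which compares $q$-Whittaker measures with Borodin's periodic Schur measure [Bor07]. Its proof uses the Hecke algebra construction of $q$-wedges from [KMS, LeTh], the usual partial trace computation for Markov traces, and Brion's theorem. For the first row we use a comparison of Macdonald measures due to Borodin [Bor18]. The form of the obstacle problem was suggested by the dressed energy equations of the Bethe ansatz [YaYa], but no Bethe ansatz enters the proofs.

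Section 2 reviews ribbon operators, and section 3 proves the identity. Section 4 compares the first column and the first row with those of Schur measures. Section 5 determines the limit shape.

## 2. Review of ribbon operators.

### 2.1. Particles and strips.

We represent $\lambda$ by particles at the sites $\lambda_i-i$, for $i\ge1$. The leftmost empty site is $-\ell(\lambda)$. Adding an $r$-ribbon moves a particle from a site $x$ to an empty site $x+r$. The height $h$ of the ribbon is the number of particles in between.

Let $\mathcal F$ be the Hilbert space with orthonormal basis $|\lambda\rangle$. Finite linear combinations of basis vectors will be called *finite vectors*. Let $u_x$ perform the move just described, with coefficient $q^{h/2}$, and give zero if the move is impossible.

A *horizontal ribbon strip* is a sequence of moves with strictly increasing starting sites. For a *vertical ribbon strip* they strictly decrease. The *spin* of a strip is half its total height. Let $U_k$ and $\widetilde U_k$ add a horizontal, respectively vertical, strip of $k$ ribbons in all possible ways, with coefficient $q^{\rm spin}$. Put
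$$m_k=1+q^k+\cdots+q^{(r-1)k}\qquad(k\ge0).$$
We use two known facts.

**(A)** [KMS, LLT97, LeTh, Lam05]. There are operators $B_k$ on finite vectors, for $k\neq0$, with $B_k^*=B_{-k}$ and $[B_k,B_l]=k\,m_{|k|}\,\delta_{k,-l}$, such that
$$\sum_kU_kz^k=\exp\sum_{k>0}\frac{B_{-k}z^k}{k},\qquad
\sum_k\widetilde U_k(-z)^k=\exp\Bigl(-\sum_{k>0}\frac{B_{-k}z^k}{k}\Bigr).$$
Thus symmetric functions act on finite vectors, with $p_k,h_k,e_k$ acting as $B_{-k},U_k,\widetilde U_k$.

**(B)** For $r\ge2$ the $B_k$ commute with the Chevalley generators $\mathsf f_i$ of quantum affine $\mathfrak{sl}_r$ [KMS, LeTh]. The operator $\mathsf f_i$ adds a square of content $i$ modulo $r$, with coefficient $(-q^{-1/2})^d$. Here $d$ is the number of addable squares of that residue above the new square, minus the number of removable ones. If no part of $\mu$ occurs $r$ or more times, then some monomial in the $\mathsf f_i$ sends $|\emptyset\rangle$ to a non-zero multiple of $|\mu\rangle$ plus terms lower in dominance order [LLT96, §6].

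For $r=1$ the $\mathsf f_i$ are to be omitted in what follows.

**2.1.1. Lemma.** *The operators $\mathsf f_i$ and $B_{-k}$, for $k>0$, generate all finite vectors from $|\emptyset\rangle$.*

*Proof.* The vectors in (B) are independent, and are killed by all $B_k$ with $k>0$. By the Heisenberg relations, their images under the monomials in the $B_{-k}$ are independent as well. These images are indexed by pairs $(\mu,\kappa)$, with $\mu$ as in (B) and $\kappa$ any partition, and have degree $|\mu|+r|\kappa|$. In each degree there are as many such pairs as partitions. ∎

A function $\chi$ on $\mathbb N$ acts on $|\lambda\rangle$ as multiplication by $\chi(\ell(\lambda))$. In particular $1_{\le N}$ projects onto the partitions with at most $N$ rows.

**2.1.2. Lemma.** *Let $A$ be $B_{-k}$, or the restriction of $\mathsf f_i$ to the partitions with a given $r$-core. If $|\chi(j+1)-\chi(j)|\le\delta$ for all $j$, then $\|[\chi,A]\|\le C_A\delta$, with $C_A$ independent of $\chi$.*

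*Proof.* The only term of $\mathsf f_i$ that changes $\ell$ adds a square to the first column. All other addable and removable squares lie above that square. Its coefficient therefore depends only on the total number of addable minus removable squares of residue $i$, which is determined by the $r$-core. This settles the case of $\mathsf f_i$.

The series $\sum\widetilde U_kz^k$ is an ordered product of the factors $1+zu_x$, and $u_x$ commutes with $u_y$ when $|x-y|>r$. The Campbell–Hausdorff formula therefore gives $B_{-k}=\sum_xb_x$, where the $b_x$ are translates of one bounded operator, and $b_x$ involves only the sites in $[x,x+rk]$. If a matrix entry of $b_x$ connects two partitions of different lengths, the leftmost empty sites of both lie in that interval. So every row and column of $[\chi,B_{-k}]$ has a bounded number of non-zero entries, each $O(\delta)$. ∎

### 2.2. The measures.

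Let $\rho=(\rho_k)_{k>0}$ be a complex sequence with $\|\rho\|^2=\sum_km_k|\rho_k|^2/k<\infty$. Define
$$\Gamma(\rho)=\exp\sum_{k>0}\frac{\rho_kB_{-k}}k,\qquad
W(\rho)=\exp\sum_{k>0}\frac{\rho_kB_{-k}-\bar\rho_kB_k}k .$$
Then $G_{\lambda/\nu}(\rho)=\langle\lambda|\Gamma(\rho)|\nu\rangle$ is the generating function $\sum_Pq^{{\rm spin}(P)}X^{{\rm wt}(P)}$ of semistandard ribbon tableaux of shape $\lambda/\nu$, specialised at $p_k=\rho_k$.

The finite vectors form a direct sum of copies of the standard representation of the Heisenberg algebra, so the usual rules for coherent states apply. The operator $W(\rho)$ is unitary with inverse $W(-\rho)$, and conjugation by it adds a scalar to each $B_k$. The product $W(\rho)W(\rho')$ equals $W(\rho+\rho')$ up to a phase. For a finite vector $b$,
$$W(\rho)b=e^{-\|\rho\|^2/2}\,\Gamma(\rho)\Gamma(-\rho)^*b,\qquad
\|\Gamma(\rho)b\|=e^{\|\rho\|^2/2}\,\|\Gamma(\rho)^*b\|.\tag{2}$$

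**2.2.1. Definition.** *The LLT measure with parameter $\rho$ is*
$$\mathbb P^{(r)}_\rho(\lambda)=|\langle\lambda|W(\rho)|\emptyset\rangle|^2=e^{-\|\rho\|^2}\,|G_{\lambda/\emptyset}(\rho)|^2 .$$

Under this measure $|\lambda|/r$ has mean $\sum m_k|\rho_k|^2$ and variance $\sum km_k|\rho_k|^2$. For $r=1$ it is a Schur measure. There are two basic examples.

- For $\rho=(\theta,0,0,\ldots)$ it is the measure (1), with $n$ a Poisson variable of mean $[r]\theta^2$.
- For $\rho_k=x_1^k+\cdots+x_n^k$ with $0\le x_i<1$, it is the law of the shape under van Leeuwen's correspondence. The input is an $n\times n$ matrix with entries in $\mathbb N^r$ and independent components. Component $h$ of entry $(i,j)$ is geometric with ratio $q^hx_ix_j$.

## 3. An identity independent of the ribbon length.

### 3.1. Informal description.

On $N$ particles, the ribbon operators can be written using a finite Hecke algebra and one rotation, and only the rotation involves $r$. The sum we want is then a weighted count of lattice points in polyhedra with vertices in $r\mathbb N^N$. Brion's theorem splits it into contributions of the vertices. With the weight $q^{|\nu|}$, every vertex except the origin contributes zero, and the origin does not see $r$.

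### 3.2. Formal description.

**3.2.1. Theorem.** *For all symmetric functions $f,g$ and all $N$, the sum*
$$\sum_\nu q^{|\nu|}\,\langle\nu|\,f^*\,1_{\le N}\,g\,|\nu\rangle\tag{3}$$
*is independent of $r$.*

This is the identity of the abstract, taken coefficient by coefficient. The choice $f=g=p_1^n$ gives claim 1.1.1.

We may assume $N\ge1$. Put $v=-q^{1/2}$. On the space with orthonormal basis $|x\rangle$, for $x\in\mathbb R^N$, define
$$T_i|x\rangle=\begin{cases}
|s_ix\rangle&\text{if }x_i<x_{i+1},\\
v\,|x\rangle&\text{if }x_i=x_{i+1},\\
|s_ix\rangle+(v-v^{-1})|x\rangle&\text{if }x_i>x_{i+1},
\end{cases}
\qquad
\pi|x\rangle=|x_2,\ldots,x_N,x_1+r\rangle,$$
where $s_i$ exchanges coordinates $i$ and $i+1$. The $T_i$ are symmetric, and give the usual tensor representation of the Hecke algebra $\mathcal H$ of the symmetric group $S_N$. The operator $\pi$ is unitary.

By an *expression* we mean a non-commutative polynomial in the $T_i$ and $\pi^{\pm1}$ whose coefficients do not depend on $r$. Products and adjoints of expressions are expressions. Write $|x|=\sum x_i$.

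**3.2.2. Lemma.** *For every expression $A$, the sum $\omega(A)=\sum_{x\in\mathbb N^N}q^{|x|}\langle x|A|x\rangle$ is independent of $r$.*

*Proof.* We recall the form of Brion's theorem that we need; see [Barv]. On the span of the indicator functions of rational polyhedra in $\mathbb R^N$ there is a linear map $\Sigma$ to rational functions of $y_1,\ldots,y_N$. It sends a polyhedron without lines to the sum of $y^x$ over its lattice points, and a polyhedron containing a line to zero. Its value on a polyhedron is the sum of its values on the tangent cones at the vertices. Consequently, if $\phi$ is constant on the faces of a finite rational hyperplane arrangement, then
$$\Sigma(\phi)=\sum_p\Sigma(\phi_p).$$
Here $p$ runs over the vertices of the arrangement, and $\phi_p$ is the germ of $\phi$ at $p$, extended conically.

Let $\phi(x)=\langle x|A|x\rangle$ if all $x_i\ge0$, and $\phi(x)=0$ otherwise. This function is constant on the faces of an arrangement formed by the coordinate hyperplanes and finitely many hyperplanes $x_i-x_j=rk$ with $k\in\mathbb Z$. All vertices lie in $r\mathbb Z^N$, and only those of the form $r\mu$ with $\mu\in\mathbb N^N$ contribute.

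*The germs.* Write a point near $r\mathbb Z^N$ as $r\mu+\xi$, with $\xi$ small. Let $\eta$ list the $\xi_i$ in order of decreasing $\mu_i$, with ties broken by increasing $i$. In the coordinates $(\mu,\eta)$ the generators act as follows.

- The operator $\pi$ sends $\mu$ to $(\mu_2,\ldots,\mu_N,\mu_1+1)$ and fixes $\eta$. Indeed, $\eta$ is ordered by increasing $i-N\mu_i$, and $\pi$ lowers all these numbers by one.
- If $\mu_i\neq\mu_{i+1}$, then $T_i$ acts on $\mu$ by its defining formula and fixes $\eta$.
- If $\mu_i=\mu_{i+1}$, then $T_i$ fixes $\mu$ and acts on $\eta$ as $T_j$, for an index $j$ determined by $\mu$ and $i$.

Hence $A$ acts by a matrix indexed by the $\mu$, whose entries lie in $\mathcal H$ and do not depend on $r$. Let $A_\mu$ be its diagonal entry at $\mu\in\mathbb N^N$, and let $c$ be the number of positive entries of $\mu$. In the coordinates $\eta$, the germ of $\phi$ at $r\mu$ is
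$$\psi_\mu(\eta)=\langle\eta|A_\mu|\eta\rangle\prod_{j>c}1_{\eta_j\ge0}.$$
This function is constant on the faces of the arrangement of all hyperplanes $\eta_i=\eta_j$ and $\eta_i=0$. Those faces are unimodular cones, generated by vectors that are, up to sign, indicator vectors of non-empty sets. So $\Sigma(\psi_\mu)$ is regular whenever all $y_i$ lie in $(0,1)$, and
$$\omega(A)=\sum_\mu q^{r|\mu|}\,\Sigma(\psi_\mu)(q,\ldots,q).$$
The term $\mu=0$ does not depend on $r$.

*The other terms vanish.* Suppose $c\ge1$, so that $\eta_1$ is unconstrained. Let $\mathcal H'$ be generated by $T_2,\ldots,T_{N-1}$. Then $\mathcal H$ is spanned by $\mathcal H'$ and $\mathcal H'T_1\mathcal H'$. An element of $\mathcal H'$ gives a function independent of $\eta_1$, on which $\Sigma$ vanishes.

Consider $aT_1b$ with $a,b\in\mathcal H'$. Both $a$ and $b$ fix the first coordinate, so only diagonal entries of $T_1$ contribute to $\langle\eta|aT_1b|\eta\rangle$. The resulting function therefore has the form
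$$\sum_{j\ge2}\tau(\eta_1-\eta_j)\,\varphi_j(\eta_2,\ldots,\eta_N).$$
Each $\varphi_j$ is constant on the faces of the analogous arrangement in $N-1$ variables. The value $\tau(d)$ is $0$, $v$ or $v-v^{-1}$ according as $d$ is negative, zero or positive. Taking $d=\eta_1-\eta_j$ as a new coordinate, we find that $\Sigma$ sends the $j$-th term to
$$\frac{v-v^{-1}y_1}{1-y_1}\;\Sigma(\varphi_j)(y_2,\ldots,y_1y_j,\ldots,y_N).$$
At $y=(q,\ldots,q)$ the second factor is regular. The first is zero, because $v^2=q$. ∎

*Proof of theorem 3.2.1.* For strictly decreasing $x\in\mathbb Z^N$, let $\hat x$ be the unit vector
$$\hat x=([N]!)^{-1/2}\sum_{x'}q^{{\rm inv}(x')/2}\,|x'\rangle .$$
Here $x'$ runs over the rearrangements of $x$, the number ${\rm inv}(x')$ counts pairs of entries in increasing order, and $[N]!$ is the $q$-factorial. Among vectors supported on $\mathbb Z^N$, the $\hat x$ span the common eigenspace of the $T_i$ for the eigenvalue $-v^{-1}$. The orthogonal projection $E$ onto that eigenspace is the corresponding idempotent of $\mathcal H$, so it is an expression.

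We compute $E\pi^k\hat x$ for $0\le k\le N$. Group the rearrangements by the set $I$ of indices of the entries that occupy the first $k$ places. The operator $\pi^k$ raises these entries by $r$ and moves them to the end. If two of the resulting entries coincide, $E$ gives zero. Otherwise let $y$ be their decreasing rearrangement.

In the scalar product with $\hat y$, an inversion inside $I$ or inside its complement is counted twice. These inversions contribute $[k]!\,[N-k]!$. A pair $i\in I$, $j\notin I$ is counted once, except that it is counted twice when $x_i<x_j<x_i+r$. Let $H$ be the number of such exceptional pairs. Then $I$ contributes
$$\frac{[k]!\,[N-k]!}{[N]!}\;q^{k(N-k)/2}\;q^{H/2}\,\hat y .$$
Moving the particles of $I$, from right to left, is a vertical ribbon strip of total height $H$. All vertical strips of $k$ ribbons on these $N$ particles arise in this way.

Identify $|\nu\rangle$, for $\ell(\nu)\le N$, with $\hat x$ for $x_i=\nu_i+N-i$. Then $1_{\le N}\widetilde U_k$ acts on these vectors as a multiple of $E\pi^kE$, with a factor independent of $r$. For $k>N$ it acts as zero.

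Adding ribbons never decreases $\ell$, so $f\mapsto1_{\le N}f$ is multiplicative. The $e_k$ generate the symmetric functions. Hence $1_{\le N}f$ acts as an expression $A_f=EA_fE$, and (3) equals $q^{-N(N-1)/2}\,\omega(A_f^*A_g)$. Lemma 3.2.2 completes the proof. ∎

## 4. The first column and the first row.

### 4.1. The first column.

Write $m\rho$ for the sequence $(m_k\rho_k)_{k>0}$, and $W^{(1)}$ for the operator $W$ in the case $r=1$.

**4.1.1. Proposition.** *For every bounded function $\chi$ on $\mathbb N$,*
$$\sum_\nu q^{|\nu|}\langle\nu|W(\rho)^*\chi W(\rho)|\nu\rangle
=\sum_\nu q^{|\nu|}\langle\nu|W^{(1)}(m\rho)^*\chi W^{(1)}(m\rho)|\nu\rangle .$$

*Proof.* Let $S|\nu\rangle=q^{|\nu|/2}|\nu\rangle$. Put $\rho'_k=q^{rk/2}\rho_k$ and $\tilde\rho_k=(1-q^{rk})\rho_k$. Using $S\,\Gamma(-\rho)=\Gamma(-\rho')S$ and both parts of (2),
$$\begin{aligned}
\sum_\nu q^{|\nu|}|\langle\lambda|W(\rho)|\nu\rangle|^2
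&=\bigl\|S\,W(-\rho)|\lambda\rangle\bigr\|^2
=e^{-\|\rho\|^2}\bigl\|\Gamma(-\rho')\,S\,\Gamma(\rho)^*|\lambda\rangle\bigr\|^2\\
&=e^{\|\rho'\|^2-\|\rho\|^2}\bigl\|S\,\Gamma(\tilde\rho)^*|\lambda\rangle\bigr\|^2\\
&=\exp\Bigl(-\sum_k\frac{|\tilde\rho_k|^2}{k(1-q^k)}\Bigr)\sum_\nu q^{|\nu|}\,|G_{\lambda/\nu}(\tilde\rho)|^2 .
\end{aligned}$$
Sum over $\ell(\lambda)\le N$, and apply theorem 3.2.1 to each homogeneous component of $\Gamma(\tilde\rho)$. The result depends on $(r,\rho)$ only through $\tilde\rho$. Since $\tilde\rho_k=(1-q^k)m_k\rho_k$, the pair $(1,m\rho)$ gives the same $\tilde\rho$. This proves the statement for every $\chi=1_{\le N}$, and hence for all bounded $\chi$. ∎

We now remove the random initial shape $\nu$.

**4.1.2. Lemma.** *Let $W_n=W(\rho^{(n)})$ for arbitrary parameters $\rho^{(n)}$. Let $\chi_n\colon\mathbb N\to[0,1]$ have Lipschitz constants tending to zero, and put $O_n=W_n^*\chi_nW_n$. Then $\langle\nu|O_n|\nu\rangle-\langle\emptyset|O_n|\emptyset\rangle\to0$ for every $\nu$.*

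*Proof.* The $O_n$ are self-adjoint contractions. It suffices to show that every weak limit $O$ of a subsequence is scalar.

Let $A$ be $\mathsf f_i$ or $B_{-k}$, and let $a,b$ be finite vectors. Conjugation by $W_n$ fixes $\mathsf f_i$ and its adjoint, and changes $B_{-k}$ by a scalar. Therefore
$$\langle a,O_nAb\rangle-\langle A^*a,O_nb\rangle=\langle W_na,[\chi_n,A]W_nb\rangle .$$
Since $W_n$ preserves $r$-cores, lemma 2.1.2 shows that the right hand side tends to zero. So $\langle a,OAb\rangle=\langle A^*a,Ob\rangle$.

Take $a=|\emptyset\rangle$. Then $O|\emptyset\rangle$ is orthogonal to all vectors $Ab$, and by lemma 2.1.1 it equals $c|\emptyset\rangle$ for a scalar $c$. The same relation shows that $Ob=cb$ implies $OAb=cAb$. A second application of lemma 2.1.1 gives $O=c$. ∎

**4.1.3. Theorem.** *For every $\delta>0$ there is an integer $d$, depending only on $\delta,r,q$, such that for all $\rho$ and $N$*
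$$\mathbb P^{(1)}_{m\rho}(\ell\le N-d)-\delta\;\le\;\mathbb P^{(r)}_\rho(\ell\le N)\;\le\;\mathbb P^{(1)}_{m\rho}(\ell\le N+d)+\delta .$$

*Proof.* Let $\chi$ equal $1$ up to $N$, equal $0$ from $N+d$ onwards, and be linear in between. Apply lemma 4.1.2 and dominated convergence to both sides of proposition 4.1.1, and divide by $\sum_\nu q^{|\nu|}$. This gives
$$\mathbb E^{(r)}_\rho\,\chi(\ell)-\mathbb E^{(1)}_{m\rho}\,\chi(\ell)\longrightarrow0\qquad(d\to\infty).$$
The convergence is uniform in $\rho$ and $N$, since the lemma allows arbitrary sequences. Both inequalities follow. ∎

So, up to a bounded shift, the first column for an alphabet $X$ has the same law as that of the Schur measure with alphabet $X,qX,\ldots,q^{r-1}X$.

### 4.2. The first row.

**4.2.1. Theorem.** *For every $\delta>0$ there is an integer $d$, depending only on $\delta,r,q$, such that for all $\rho$ and $M$*
$$\mathbb P^{(r)}_\rho(\lambda_1\le rM)\;\ge\;\mathbb P^{(1)}_\rho(\lambda_1\le M-d)-\delta.\tag{4}$$
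*For the two examples following definition 2.2.1, one also has*
$$\mathbb P^{(r)}_\rho(\lambda_1\le rM)\;\le\;\mathbb P^{(1)}_\rho(\lambda_1\le M).\tag{5}$$

*Proof of* (4). Put $t=q^r$ and $\rho^\omega_k=(-1)^{k-1}\rho_k$. Let $\mathbb Q^{s}$ be the probability measure on partitions $\kappa$ proportional to $P_\kappa(\rho^\omega;s,t)\,\overline{Q_\kappa(\rho^\omega;s,t)}$. Here $P_\kappa,Q_\kappa$ are the Macdonald polynomials of [Mac, Ch. VI].

By (A), the map $f\mapsto f|\emptyset\rangle$ is an isometry for Macdonald's scalar product with parameters $(t,q)$. The $P_\mu(t,q)$ with $\mu_1\le M$ span the same space as the products of at most $M$ elementary functions. A vertical ribbon strip increases $\lambda_1$ by at most $r$. So the image of that space is supported on partitions with $\lambda_1\le rM$.

Project $W(\rho)|\emptyset\rangle$ onto this image. By the Cauchy identity and duality [Mac, VI (4.13), (5.1)], its component along $P_\mu(t,q)$ has squared norm $\mathbb Q^q(\mu')$, where $\mu'$ is the transpose of $\mu$. Thus
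$$\mathbb P^{(r)}_\rho(\lambda_1\le rM)\ge\mathbb Q^q(\ell\le M).$$
On the other hand $\mathbb Q^t$ is a Schur measure, and $\mathbb Q^t(\ell\le M)=\mathbb P^{(1)}_\rho(\lambda_1\le M)$.

We compare $\mathbb Q^q$ with $\mathbb Q^t$ by the method of [Bor18]. The expectation under $\mathbb Q^s$ of
$$O_L(\kappa)=\prod_{i=1}^{\ell(\kappa)}\frac{1+s^{\kappa_i}t^{L-i}}{1+t^{L-i}}\in[0,1]$$
does not depend on $s$. To see this in $n$ variables, apply the Macdonald operator with eigenvalue $\prod_{i\le n}(1+s^{\kappa_i}t^{L-i})$ to the Cauchy kernel in $X$ and $Y$. The coefficients of that operator do not involve $s$. The shift $x_i\mapsto sx_i$ multiplies the kernel by $\exp(-\sum_k(1-t^k)x_i^kp_k(Y)/k)$, which does not involve $s$ either. As $n$ is arbitrary, we obtain an identity of symmetric functions, which may be specialised.

Let $s\in\{q,t\}$. If $\ell(\kappa)\le L-j$, then $O_L\ge\prod_{i\ge j}(1+t^i)^{-1}$. If $\ell(\kappa)\ge L+j$, then $O_L\le((1+q)/2)^j$. Hence $\mathbb Q^q(\ell\le L+j)\ge\mathbb Q^t(\ell\le L-j)-\delta$ for $j$ large, uniformly in $\rho$ and $L$. This proves (4).

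*Proof of* (5). Fix $\mu,\nu$, and consider the shapes $\kappa$ for which $\kappa/\mu$ and $\kappa/\nu$ are horizontal ribbon strips. By the main theorem of [vLee], they correspond bijectively to pairs $(a,\lambda)$, where $a=(a_0,\ldots,a_{r-1})\in\mathbb N^r$ and $\mu/\lambda$, $\nu/\lambda$ are horizontal ribbon strips. The bijection satisfies
$$|\kappa/\mu|=|\nu/\lambda|+r\sum_ha_h,$$
$${\rm spin}(\kappa/\mu)+{\rm spin}(\kappa/\nu)={\rm spin}(\mu/\lambda)+{\rm spin}(\nu/\lambda)+\sum_hh\,a_h .$$
Any family of bijections with these two properties defines a correspondence by Fomin's growth diagrams, and gives the same law for the final shape.

Lengthening the first row by $r$ is an injection of the set of shapes $\kappa$ into itself, and it preserves both spins. So each $\kappa$ arises in a unique way by applying this injection some number of times to a shape $\kappa^\circ$ outside its image. In the generating series for size and spin, this gives the same geometric factor as $a_0$ does on the other side. Cancel that factor. The shapes $\kappa^\circ$ can then be matched with the pairs $(a,\lambda)$ that have $a_0=0$, respecting size and spin.

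Choose such a matching, and let $a_0$ count the applications of the injection. The resulting bijection satisfies
$$\kappa_1\ge\max(\mu_1,\nu_1)+ra_0 .$$
By induction over the growth diagram, the first row of the final shape is at least $r$ times the last passage time through the matrix of components $a_0$. By the classical Knuth correspondence, that time is distributed as $\lambda_1$ under $\mathbb P^{(1)}_\rho$. This proves (5) for the second example. The first follows by taking all $x_i=\theta/n$ and letting $n\to\infty$. ∎

### 4.3. Tracy–Widom fluctuations.

*Proof of claim 1.1.2.* Let $\rho=(\theta,0,\ldots)$. By [BDJ], under $\mathbb P^{(1)}_\rho$ each of $(\lambda_1-2\theta)/\theta^{1/3}$ and $(\ell-2\theta)/\theta^{1/3}$ converges to the GUE Tracy–Widom law as $\theta\to\infty$. Theorems 4.2.1 and 4.1.3 give the same limit under $\mathbb P^{(r)}_\rho$ for
$$\frac{\lambda_1-2r\theta}{r\theta^{1/3}}\qquad\text{and}\qquad\frac{\ell-2[r]\theta}{([r]\theta)^{1/3}} .$$

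The shapes in the recording tableau couple the measures (1) so that $\lambda$ increases with $n$. With probability tending to one, $n$ lies between Poisson variables with means $[r]\theta_\pm^2$, where $\theta_\pm=\sqrt{n/[r]}\pm n^{1/12}$. Since $n^{1/12}=o(n^{1/6})$, the claim follows. ∎

For van Leeuwen's correspondence with all $x_i=a\in(0,1)$, theorem 4.2.1 and [Joh] similarly show that $\lambda_1/r$ has GUE Tracy–Widom fluctuations. The centre is $2an/(1-a)$, and the scale is $(a(1+a)n)^{1/3}/(1-a)$.

## 5. The limit shape.

### 5.1. Informal description.

A Schur function of $N$ ordinary and $M$ dual variables vanishes unless $\lambda_{N+1}\le M$. We shall write $\rho$, up to a bounded error, as the sum of two parts. One part creates about $N$ rows, and the other lengthens each row by at most $rM$. Every such decomposition confines $\lambda$ to a hook, and the obstacle problem selects one hook for each diagonal. The intersection of these hooks has exactly the area that $\lambda$ must have, so $\lambda$ fills it.

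Theorem 3.2.1 supplies the correct number of rows for the first part. The elementary bound of $r$ rows for each variable would be too weak.

### 5.2. Formal description.

We state the argument so that it covers Macdonald polynomials as well. Consider operators $B_k$ on $\mathcal F$ with the adjoints and commutators of (A), where $B_{-k}$ raises the size by $rk$. We now allow any sequence $(m_k)_{k\ge0}$ that lies between two positive constants and has $m_0=r$. Define $W(\rho)$ and $\mathbb P_\rho$ as before. We require two properties, in which the $z_j$ are arbitrary points of the open unit disc.

**(H1)** If $\rho_k=-\sum_{j=1}^Mz_j^k$, then $\langle\lambda|W(\rho)|\nu\rangle=0$ unless $\lambda_i\le\nu_i+rM$ for all $i$.

**(H2)** If $m_k\rho_k=\sum_{j=1}^Nz_j^k$, then for each fixed $\nu$ the norm of $1_{>N+d}\,W(\rho)|\nu\rangle$ tends to zero as $d\to\infty$, uniformly in $N$ and the $z_j$.

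**5.2.1. Proposition.** *The ribbon operators satisfy* (H1) *and* (H2).

*Proof.* In (2), the factor $\Gamma(-\rho)^*$ only removes squares. In the situation of (H1), $\Gamma(\rho)$ adds $M$ vertical ribbon strips, each of which lengthens a row by at most $r$. This proves (H1).

In the situation of (H2), $W^{(1)}(m\rho)$ removes squares and then adds $N$ ordinary horizontal strips. So it increases $\ell$ by at most $N$. Proposition 4.1.1 gives
$$q^{|\nu|}\,\bigl\|1_{>N+d}\,W(\rho)|\nu\rangle\bigr\|^2\le\sum_{\ell(\kappa)>d}q^{|\kappa|},$$
and the right hand side tends to zero. ∎

Write $\hat f(k)=\int f(\alpha)e^{ik\alpha}$, and let $\mathsf M$ multiply $\hat f(k)$ by $m_{|k|}$. Let $\rho^{(\theta)}$ be a family of parameters such that, for some $C$ and some $a<1$,
$$|\rho^{(\theta)}_k|\le C\theta a^k,\qquad\rho^{(\theta)}_k/\theta\to\xi_k\quad\text{as }\theta\to\infty.\tag{6}$$
Let $\epsilon$ be the real function of mean zero with $\hat\epsilon(k)=\xi_k$ for $k>0$.

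**5.2.2. Lemma.** *For each real $x$ there is a unique pair of square integrable functions with*
$$f_x\ge0,\qquad g_x\ge0,\qquad f_xg_x=0,\qquad g_x=\mathsf M(f_x+\epsilon-x).\tag{7}$$
*The functions $I(x)=\int g_x$ and $J(x)=r\int f_x$ are continuous, and $J(x)-I(x)=rx$. The function $\Omega=\min(I,J)$ is positive exactly when $r^{-1}\min\mathsf M\epsilon<x<\max\epsilon$, and*
$$\int_{-\infty}^{\infty}\Omega(x)\,dx=\sum_{k>0}m_k|\xi_k|^2.\tag{8}$$

*Proof.* Give the real square integrable functions the scalar product $(u,w)=\int u\,\mathsf Mw$. The closed convex cone $\{u\le0\}$ has polar cone $\{w:\mathsf Mw\ge0\}$. Every vector is uniquely the sum of two orthogonal vectors from these cones, namely its two projections. Writing this decomposition as
$$\epsilon-x=-f_x+w_x,\qquad g_x=\mathsf Mw_x,$$
is equivalent to (7). Projections are continuous, and taking means in (7) gives $J-I=rx$.

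We have $g_x=0$ exactly when $\epsilon-x\le0$. We have $f_x=0$ exactly when $\mathsf M\epsilon-rx\ge0$. This determines where $\Omega$ is positive.

The gradient of half the squared norm of the projection onto a closed convex cone is that projection. Hence
$$\tfrac12\tfrac d{dx}(w_x,w_x)=(w_x,-1)=-I(x),\qquad
\tfrac12\tfrac d{dx}(f_x,f_x)=(f_x,1)=J(x).$$
Since $\Omega=I$ for $x\ge0$ and $\Omega=J$ for $x\le0$, the integral of $\Omega$ is $\frac12(w_0,w_0)+\frac12(f_0,f_0)=\frac12(\epsilon,\epsilon)$. This is (8). ∎

**5.2.3. Lemma.** *Assume* (H1), (H2) *and* (6)*. Fix $x$ and $\delta>0$. With $\mathbb P_{\rho^{(\theta)}}$-probability tending to one:*

1. *$\lambda_i\le\theta(J(x)+\delta)$ for all $i>\theta(I(x)+\delta)$;*
2. *$\lambda_1\le\theta(r\max\epsilon+\delta)$;*
3. *$\ell(\lambda)\le\theta(-\min\mathsf M\epsilon+\delta)$.*

*Proof.* Put $\gamma=\delta/(2r)$. For $a<\beta<1$, let $\epsilon'$ be the real function of mean zero whose Fourier coefficients for $k>0$ are $\rho_k^{(\theta)}/(\theta\beta^k)$. By (6) we can fix $\beta$ so close to $1$ that, for all large $\theta$,
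$$|\epsilon'-\epsilon|\le\gamma\quad\text{and}\quad|\mathsf M\epsilon'-\mathsf M\epsilon|\le\gamma$$
everywhere. Put $g=g_x$ and $f=f_x+\gamma+\epsilon-\epsilon'$. Both functions are non-negative, and
$$\rho^{(\theta)}_k=\theta\beta^k\bigl(\hat g(k)/m_k-\hat f(k)\bigr)\qquad(k>0).\tag{9}$$

Let $N=\lfloor\theta\int g\rfloor$. Choose $N$ angles $\alpha_j$ whose counting function differs by at most one from the distribution function of $\theta g\,d\alpha/2\pi$. Integration by parts gives
$$\Bigl|\sum_je^{ik\alpha_j}-\theta\hat g(k)\Bigr|\le1+2\pi k .$$
Choose $M=\lfloor\theta\int f\rfloor$ angles $\alpha'_j$ for $f$ in the same way. Define
$$\rho'_k=\frac1{m_k}\sum_{j=1}^N(\beta e^{i\alpha_j})^k,\qquad
\rho''_k=-\sum_{j=1}^M(\beta e^{i\alpha'_j})^k,\qquad
\rho^\circ=\rho^{(\theta)}-\rho'-\rho''.$$
Then $|\rho^\circ_k|\le C'k\beta^k$, uniformly in $\theta$. Up to a phase,
$$W(\rho^{(\theta)})|\emptyset\rangle=W(\rho'')\,W(\rho')\,W(\rho^\circ)|\emptyset\rangle .$$

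The mean of $|\lambda|$ under $\mathbb P_{\rho^\circ}$ is bounded. So, up to an arbitrarily small error in norm, $W(\rho^\circ)|\emptyset\rangle$ is supported on a finite set of partitions that does not depend on $\theta$. By (H2), the norm of $1_{>N+d}\,W(\rho')W(\rho^\circ)|\emptyset\rangle$ tends to zero as $d\to\infty$, uniformly in $\theta$.

By (H1), the unitary operator $W(\rho'')$ sends vectors supported on $\ell\le N+d$ to vectors supported on $\lambda_{N+d+1}\le rM$. Since $N\le\theta I(x)$ and $rM\le\theta(J(x)+\delta/2)$, taking $d=\lfloor\sqrt\theta\rfloor$ proves the first statement.

For the second take $x=\max\epsilon$. Then $g=0$ and $\rho'=0$, so (H1) applies directly to the finite set of partitions above.

For the third use $f=0$ and $g=\mathsf M\epsilon'-\min\mathsf M\epsilon+\gamma$, which also satisfy (9). Then $\rho''=0$, and (H2) gives the bound. ∎

Let $d_\lambda(c)$ be the number of squares of $\lambda$ on the diagonal of content $c$.

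**5.2.4. Theorem.** *Assume* (H1), (H2) *and* (6)*. Then, in $\mathbb P_{\rho^{(\theta)}}$-probability,*
$$\sup_x\bigl|\theta^{-1}d_\lambda(\lfloor r\theta x\rfloor)-\Omega(x)\bigr|\to0,\qquad
\frac{\lambda_1}\theta\to r\max\epsilon,\qquad
\frac{\ell(\lambda)}\theta\to-\min\mathsf M\epsilon .$$
*Thus the rescaled boundary of $\lambda$ converges to the curve $(I(x),J(x))$. In particular this holds for the LLT measures, for all $r$ and all $0<q<1$.*

*Proof.* Put $D(x)=\theta^{-1}d_\lambda(\lfloor r\theta x\rfloor)$. Then $|D(x)-D(x')|\le r|x-x'|+1/\theta$. By the last two parts of lemma 5.2.3, $D$ is supported in a fixed compact interval with probability tending to one.

If the square $(i,j)$ lies outside $\lambda$, then $d_\lambda(j-i)\le\min(i,j)$. So the first part of that lemma gives $D(x)\le\Omega(x)+o(1)$ in probability for each $x$. Using a finite net of values of $x$, we find that $\sup(D-\Omega)_+\to0$ in probability.

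Moreover $\int D\,dx=|\lambda|/(r\theta^2)$. By the formulas for the mean and variance in §2.2, this converges in probability to $\sum m_k|\xi_k|^2$. By (8) that number is $\int\Omega\,dx$. Therefore $\int|D-\Omega|\,dx\to0$, and the Lipschitz bound makes the convergence uniform.

The upper bounds on $\lambda_1$ and $\ell(\lambda)$ are in lemma 5.2.3. The lower bounds follow because $\Omega$ is positive on the interval given in lemma 5.2.2. ∎

### 5.3. Examples.

**Coloured permutations.** Here $\epsilon=2\cos\alpha$. Theorem 5.2.4 and the coupling of §4.3 prove claim 1.1.3. For $r=1$ the operator $\mathsf M$ is the identity, so $g_x=(2\cos\alpha-x)_+$, and we recover the curve of [LoSh, VeKe].

**Van Leeuwen's correspondence.** Take an $n\times n$ matrix with all $x_i=a$, and $\theta=n$. Then $\epsilon=2\sum_{k>0}a^k\cos k\alpha$. The limit shape meets the axes at
$$\frac{\lambda_1}n\to\frac{2ra}{1-a},\qquad\frac{\ell(\lambda)}n\to\sum_{h=0}^{r-1}\frac{2aq^h}{1+aq^h}.$$

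**Coupled plane partitions.** Consider sequences $(\lambda^{(j)})_{j\in\mathbb Z}$ of partitions, almost all empty. They grow by horizontal ribbon strips up to $j=0$, and shrink by such strips afterwards. Give a sequence the weight $u^{\sum|\lambda^{(j)}|/r}\,q^{\sum{\rm spin}}$, where $0<u<1$. The $r$-quotient identifies these sequences with $r$-tuples of plane partitions, and the spin couples them.

By the Heisenberg relations, $\lambda^{(j)}$ has law proportional to $G_{\lambda/\emptyset}(X)\,G_{\lambda/\emptyset}(u^{|j|}X)$, with $X=(u^{1/2},u^{3/2},\ldots)$. By homogeneity this is $\mathbb P^{(r)}_\rho$ for
$$\rho_k=\frac{u^{k(|j|+1)/2}}{1-u^k}.$$
Let $u=e^{-1/\theta}$ and $j=\lfloor\tau\theta\rfloor$ with $\tau\neq0$. Then (6) holds with $\xi_k=e^{-k|\tau|/2}/k$.

**5.3.1. Corollary.** *For each $\tau\neq0$, the rescaled slice $\lambda^{(j)}$ has the limit shape of theorem 5.2.4, with $\epsilon=-2\log|1-e^{-|\tau|/2+i\alpha}|$. The two branches of the arctic curve are given by*
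$$\frac{\lambda^{(j)}_1}\theta\to-2r\log\bigl(1-e^{-|\tau|/2}\bigr),\qquad
\frac{\ell(\lambda^{(j)})}\theta\to2\sum_{h=0}^{r-1}\log\bigl(1+q^he^{-|\tau|/2}\bigr).\qquad∎$$

**Macdonald measures.** Fix $0\le s,t<1$. Put $r=1$, $m_0=1$, and $m_k=(1-s^k)/(1-t^k)$ for $k>0$.

**5.3.2. Corollary.** *Let $Z$ be the specialisation $p_k=m_k\rho_k^{(\theta)}$, where $\rho^{(\theta)}$ satisfies* (6)*. The conclusions of theorem 5.2.4 hold for the measure proportional to $P_\lambda(Z;s,t)\,\overline{Q_\lambda(Z;s,t)}$.*

*Proof.* Identify $|\lambda\rangle$ with $P_\lambda/\|P_\lambda\|$ for Macdonald's scalar product, and let $B_{-k}$ be multiplication by $p_k$. The Heisenberg relations hold with the stated $m_k$, and the Cauchy identity identifies $\mathbb P_\rho$ with the stated measure.

By the Pieri rules [Mac, VI (6.24)], $\Gamma(-\rho)^*$ only removes squares. In the situation of (H1), $\Gamma(\rho)$ adds $M$ vertical strips. In that of (H2), it adds $N$ horizontal strips. Both properties follow from (2). ∎

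This applies to the slices $\tau\neq0$ of the weighted plane partitions of Vuletić [Vul]. In the Hall–Littlewood case the boundary of the base was found by Dimitrov [Dim]. The corollary gives the whole slice.

## 6. Conclusion.

The spin changes both the shape and the fluctuations of a large ribbon tableau, and both can be computed. The shape is governed by the Heisenberg structure constants $m_k$, through the obstacle problem (7). For coloured permutations and square matrices, the first row and the first column behave like those of two different Schur measures.

Theorem 3.2.1 allows two unrelated alphabets, but our probabilistic arguments use unitarity. They therefore cover only measures whose two specialisations agree up to scaling and complex conjugation. Rectangular matrices and the coupled Aztec diamonds of [CGK] are not of that kind, and we do not determine their limit shapes. It would also be interesting to have a bijective proof of claim 1.1.1.
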